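# The Traveling Salesman Problem in Polygonal Domains and Planar Graphs in $2^{O(\sqrt m)}$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A shortest tour through $m$ points in the Euclidean plane can be computed in $2^{O(\sqrt m)}$ time. The algorithm relies on a packing property that fails for geodesic distances, even in locally-fat simple polygons. We show that the Euclidean bound can nevertheless be matched, with no assumption on fatness or doubling dimension: a shortest tour through $m$ sites in any polygonal domain with $n$ vertices, possibly with holes, can be computed in $2^{O(\sqrt m)}+n^{O(1)}$ time.

More generally, we solve Subset TSP with $m$ sites in an undirected edge-weighted planar graph in the same time bound. This removes the factor $\log m$ from the exponent in the algorithms of Klein and Marx and of Marx, Pilipczuk, and Pilipczuk.

## 1 Introduction

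**Motivation and background.** When points lie in a polygon and distances are measured along shortest paths, one would like to solve algorithmic problems as fast as in the Euclidean plane. The usual obstacle is that Euclidean algorithms rest on packing arguments, while a polygon can branch arbitrarily often within a small region.

De Berg, Bose, and Theocharous [3] recently studied whether fatness restores these arguments. They proved that $(\alpha,\beta)$-covered domains have bounded doubling dimension, and that locally-fat polygons need not. This leaves the question of whether Euclidean running times are attainable in polygons that are not well behaved. We answer it for the traveling salesman problem (TSP), where packing is the key to the Euclidean bound.

**Exact algorithms for TSP.** De Berg, Bodlaender, Kisfaludi-Bak, and Kolay [2] improved the long-standing $2^{O(\sqrt m\log m)}$ bound for Euclidean TSP in the plane to $2^{O(\sqrt m)}$. They use the fact that a square meets only $O(1)$ edges of an optimal tour that are longer than its side. This fails in the locally-fat polygon of [3], which consists of many winding corridors of length about 1 attached to a triangle of side 1. If we put a site at the end of each corridor, then every tour edge is long and visits the triangle.

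TSP in a polygonal domain reduces to *Subset TSP* in a planar graph. Here we are given a planar graph with $n$ vertices and non-negative edge lengths, and we want a shortest closed walk through $m$ specified vertices. If all vertices must be visited, then $2^{O(\sqrt n)}$ time suffices [8]. For general $m$, Klein and Marx [11] obtained a running time of $2^{O(\sqrt m\log m)}n^{O(1)}$ for polynomially bounded integer lengths. Marx, Pilipczuk, and Pilipczuk [13] extended this to arbitrary lengths and to directed graphs. Alkema, de Berg, Monemizadeh, and Theocharous [1] gave a simpler algorithm, with the same exponent, for simple polygons. We know of no better published bound, even for simple polygons.

**Our contribution.** We close the gap between the geodesic and the Euclidean problem.

- Subset TSP in an undirected planar graph can be solved deterministically in $2^{O(\sqrt m)}+n^{O(1)}$ time (Theorem 11).
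- The same bound holds for TSP in a polygonal domain with holes, and on a polyhedral terrain (Corollary 12).

A smaller order of growth in the exponent would also improve the Euclidean algorithm, and would contradict the Exponential Time Hypothesis [2]. (Recent preprints report slightly subexponential algorithms that contradict this hypothesis; see [9]. None of our results depends on it.) The constant in our exponent is enormous, because of a Ramsey-type step.

The known algorithms guess a separator formed by $O(\sqrt m)$ objects, and spend $\Theta(\log m)$ bits on each. We reduce this to $O(1)$ bits on average, in three steps.

- In Section 2 we replace the Euclidean packing property by one that holds in every metric. It comes from the analysis of the 2-opt heuristic [5, 10]. We use it to define a polytope of fractional packings.
- In Section 3 we prove that, in a planar graph, every point of this polytope has weighted crossing number $O(m)$. This is a fractional counterpart of Klein and Marx's bound on the crossings between an optimal and a locally optimal tour. It lets us compute, by linear programming, weights that predict the edges of an optimal tour.
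- In Section 4 we use these weights to list $2^{O(\sqrt m)}$ separators, one of which fits the optimal tour. As in [13], the analysis overlays the tour with a known graph and contracts each tour edge to a vertex. The new point is that the known graph is adapted to the weights, so that a separator has a short description as a walk.

Section 5 combines the separators with the rank-based approach [4], as is done in [2].

**Notation.** Let $G$ be the input graph, which we assume to be connected and embedded in the sphere. Let $S$ be the set of $m\ge4$ vertices to be visited, which we call *sites*, and let $d(u,v)$ denote distance in $G$. Edge lengths will only be added and compared. Logarithms are binary, and plane multigraphs may have loops.

By inserting $O(n)$ edges of length zero, we ensure that every site is a leaf and that $G$ has maximum degree three. We then add $2^i\eta$ to the length of the $i$-th edge, for a sufficiently small $\eta>0$ that is handled symbolically. Now all lengths are positive and shortest paths are unique, and an optimal solution remains optimal for the original lengths. By uniqueness, two shortest paths intersect in a path or not at all.

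A *link* is an unordered pair $e=ab$ of distinct sites. Its length is $d(a,b)$, and $\pi(e)$ is the shortest path between $a$ and $b$. For $X\subseteq S$, let $E(X)$ be the set of links within $X$. A *tour* is a set of links forming a Hamiltonian cycle on $S$, and our task is to find a shortest tour. For a vector $x$ indexed by links, we write $x(F):=\sum_{e\in F}x_e$, and $\|x\|$ for the sum of all its entries.

## 2 The structure of optimal tours

We need two properties of optimal tours, one metric and one topological.

### 2.1 Optimal tours have a packing property

For vertices $u,v$ of $G$, let $Q(u,v)$ be the set of links whose endpoints can be named $a,b$ such that
$$d(a,u)+d(b,v)<d(a,b).$$
Let $Q(u)$ be the set of links $e$ with $u\in\pi(e)$. The following argument is the one used by Hougardy, Zaiser, and Zhong [10] to analyze 2-opt.

**Lemma 1.** *An optimal tour contains at most two links from any set $Q(u,v)$.*

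*Proof.* Suppose it contains three, and orient the tour. After possibly exchanging $u$ and $v$, there are two directed tour links $a\to b$ and $a'\to b'$ with $d(a,u)+d(b,v)<d(a,b)$ and $d(a',u)+d(b',v)<d(a',b')$. The triangle inequality gives
$$d(a,a')+d(b,b')<d(a,b)+d(a',b').$$
If the two links are consecutive then both sides are equal, a contradiction. Otherwise, replacing them by $aa'$ and $bb'$ gives a shorter tour. ∎

A *packing* on $X\subseteq S$ is a vector $x\in[0,1]^{E(X)}$ with $x(Q(u,v))\le2$ for all vertices $u,v$. The packings form a polytope $K(X)$ with polynomially many constraints. If $\pi(e)$ uses an edge $uv$ of $G$, then $e\in Q(u,v)$. Since degrees are at most three and sites are leaves, every packing satisfies
$$x(Q(u))\le6\ \text{ for every vertex }u,\qquad x(Q(a))\le2\ \text{ for every site }a. \tag{1}$$

### 2.2 Some optimal tour has no crossings

Shortest paths may overlap, so we first pull them apart. Replace every vertex of $G$ by a small disk and every edge by a thin band, and put each site at the center of its disk.

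A *layout* of a set of links specifies, for each band, an order of the links whose paths use it. We draw these links in that order as disjoint strands through the band. In the disk of a site, we join the strands to the center. In any other disk, we join the two strands of each link by a straight chord, with no three chords through one point. Each link $e$ thus becomes a simple curve $\gamma_e$. Two curves can cross only if their paths share a vertex.

**Lemma 2.** *In polynomial time we can compute a layout of $E(S)$ such that*

1. *any two curves cross at most once, and curves with a common endpoint do not cross;*
2. *there is an optimal tour whose curves do not cross.*

*Proof.* Suppose two chords in a disk cross, and we pair up their four ends in one of the other two ways. The new chords do not cross, and no third chord crosses them more often than it crossed the old ones. Hence such a *re-pairing* decreases the number of crossings.

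Start with any layout. Suppose two curves cross in the disk of $u$ and meet again in the disk of $v$, in a crossing or a common endpoint. Their paths coincide between $u$ and $v$. Exchange their positions in all bands of this subpath. This causes a re-pairing at $u$ and possibly at $v$, and elsewhere it only renames strands. There are $O(m^4n)$ crossings initially, so polynomially many exchanges establish the first property.

For the second property, choose an optimal tour $O$, together with a layout of its own links, with as few crossings as possible. By the exchange just described, links with a common endpoint do not cross.

Suppose two other links $a\to b$ and $a'\to b'$ of the oriented tour cross. Re-pair their chords so that $a$ is joined to $a'$ and $b$ to $b'$. The new curves follow walks of the same total length, and replacing $ab,a'b'$ by $aa',bb'$ gives a tour. Since $O$ is optimal, the new tour is optimal too, and the two walks are $\pi(aa')$ and $\pi(bb')$. We have found a layout of an optimal tour with fewer crossings, a contradiction. So $O$ has a layout without crossings.

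Finally, for two links without a common endpoint, the parity of their number of crossings does not depend on the layout. Indeed, reversing their order in one band creates or destroys a crossing in each of the two adjacent disks. Any two such links of $O$ therefore cross an even number of times in the computed layout. By the first property, no two curves of $O$ cross there. ∎

We fix this layout from now on. A set of links is *admissible* if its curves do not cross and it contains at most two links from each $Q(u,v)$. By Lemmas 1 and 2, some optimal tour is admissible. Subsets of admissible sets are admissible.

## 3 The crossing number of a packing

In this section and the next, $X\subseteq S$ is a set of $k\ge4$ sites, and we only consider links in $E(X)$. Given a packing $x$, we assign weight $x_ex_f$ to a crossing of $\gamma_e$ and $\gamma_f$. Let $\mathrm{cr}(x)$ be the total weight of all crossings.

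**Theorem 3.** *Every packing $x\in K(X)$ satisfies $\mathrm{cr}(x)=O(k)$.*

We use planarity to show that a packing with many crossings contains a heavy set of links in which a constant fraction of the pairs cross. We then use the packing constraints to show that no such set exists.

**Subdividing the sphere.** The first lemma uses a net for the crossing distance, in the spirit of Chazelle and Welzl [6].

**Lemma 4.** *Let $x\in K(X)$ and $M\ge1$. There is a connected plane multigraph $\Delta$, whose vertex set contains $X$, with the following properties.*

1. *$\Delta$ has at most $k+2\,\mathrm{cr}(x)/M^2$ vertices and at most twice as many faces. Each face has at most four sides.*
2. *Apart from the sites, $\Delta$ meets the curves only where an edge of $\Delta$ properly crosses a single curve.*
3. *Cut the curves into* pieces *at these crossings, and give each piece of $\gamma_e$ weight $x_e$. Then the pieces in any face of $\Delta$ have total weight at most $92M$.*

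*For rational $x$ and $M$, we can compute $\Delta$ in polynomial time.*

*Proof.* The arrangement of all curves $\gamma_e$ with $e\in E(X)$ is connected. Take its dual graph, and give an arc that crosses $\gamma_e$ length $x_e$. Add every site of $X$ as a node, joined to the surrounding cells by one arc of length zero per corner. The resulting plane multigraph $H$ is connected. It has a quadrilateral face for each crossing, a triangular face for each end of a curve, and no other faces.

Start with $N:=X$. As long as some node of $H$ has distance more than $10M$ from $N$, add it to $N$. We claim that $|N\setminus X|\le2\,\mathrm{cr}(x)/M^2$.

Let $z\in N\setminus X$, so that $z$ is a cell. Walk from $z$ alongside one of the curves bounding it, until the curves we have crossed have total weight at least $M$. This is a walk in $H$ of length at most $M+1\le2M$. For each curve $\gamma_f$ that it crosses, start a second walk where $\gamma_f$ was met, and follow $\gamma_f$ under the same stopping rule. All these walks stay within distance $4M$ of $z$. None reaches the end of its curve, since the sites are farther away.

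By Lemma 2, the first walk crosses distinct curves. Each crossing is thus passed by at most two of the second walks, and the crossings they pass have total weight at least $M^2/2$. Any two cells around a crossing are within distance $2\le2M$ of each other. Hence, if a crossing were passed for two different nodes of $N\setminus X$, these nodes would be within distance $10M$, which is impossible. This proves the claim.

Take a shortest-path forest in $H$ with root set $N$, and contract each tree to its root. We draw the contraction by extending every remaining arc at both ends, alongside the forest paths, to the roots. Each resulting edge crosses curves of total weight at most $20M+1\le21M$, counted with multiplicity. Faces still have at most four sides.

As long as some face has at most two sides, delete one of its edges. This edge is not a bridge, since the graph is connected and has more than two vertices. The merged face again has at most four sides. Let $\Delta$ be the final graph. All its faces have at least three sides, so by Euler's formula there are at most $2|N|$ of them.

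Every piece in a face ends on a side of that face, or at a corner that is a site. By (1), the pieces in a face have total weight at most $4\cdot21M+4\cdot2\le92M$. ∎

**Sets with many crossings are light.** The second lemma does not use planarity.

**Lemma 5.** *For every $\rho>0$ there is a constant $W(\rho)$ with the following property. If $x\in K(X)$, and the crossings between the links of a set $F$ have total weight at least $\rho\cdot x(F)^2$, then $x(F)\le W(\rho)$.*

*Proof.* Assume $x(F)>0$. For every crossing pair $e,f$, fix a vertex $z(e,f)\in\pi(e)\cap\pi(f)$. Put $r:=82$ and $s:=3^{2^{82}}+1$. Draw links $e_1,\dots,e_r,f_1,\dots,f_s$ independently from $F$, where $e$ has probability $x_e/x(F)$.

Two such random links cross with probability at least $\rho$. By Jensen's inequality, $f_1$ crosses all of $e_1,\dots,e_r$ with probability at least $\rho^r$. Applying it again shows that, with probability at least $\rho^{rs}$, every $e_i$ crosses every $f_j$. Suppose this happens, and write $z_{ij}:=z(e_i,f_j)$.

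By the Erdős–Szekeres theorem, any sequence of $t^2+1$ numbers has a weakly monotone subsequence of $t+1$ terms. Applying this once for each $e_i$, we find four indices $j$ whose vertices $z_{ij}$ appear in monotone order along every $\pi(e_i)$. Renumber them $1,\dots,4$, keeping their order. Two more applications give four indices $i$, again renumbered $1,\dots,4$, whose vertices $z_{ij}$ appear in monotone order along $\pi(f_j)$ for $j=1$ and $j=4$. We claim that at least one of the following holds:
$$\begin{gathered}e_1\in Q(z_{21},z_{24}),\qquad e_4\in Q(z_{31},z_{34}),\qquad e_2\in Q(z_{31}),\\ f_1\in Q(z_{12},z_{42}),\qquad f_4\in Q(z_{13},z_{43}).\end{gathered}\tag{2}$$

Suppose none holds. Put $h_i:=d(z_{i1},z_{i4})$ and $v_j:=d(z_{1j},z_{4j})$. Write $e_1=ab$, where $a,z_{11},z_{14},b$ appear in this order on $\pi(e_1)$. Since $e_1\notin Q(z_{21},z_{24})$,
$$d(a,b)\le d(a,z_{21})+d(b,z_{24})\le d(a,b)-h_1+d(z_{11},z_{21})+d(z_{14},z_{24}).$$
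Thus $h_1\le d(z_{11},z_{21})+d(z_{14},z_{24})$. In the same way, $h_4\le d(z_{31},z_{41})+d(z_{34},z_{44})$. Adding these and using the order along $\pi(f_1)$ and $\pi(f_4)$ gives
$$h_1+h_4\le v_1+v_4-d(z_{21},z_{31})<v_1+v_4.$$
The last inequality holds because $e_2\notin Q(z_{31})$ implies $z_{21}\ne z_{31}$. The symmetric argument for $f_1$ and $f_4$ gives $v_1+v_4\le h_1+h_4$. This contradiction proves the claim.

Each statement in (2) says that one sampled link lies in a set of weight at most 6 that is determined by *other* samples. For a fixed choice of the eight original indices, the probability that this set is defined and contains the link is therefore at most $6/x(F)$. There are at most $r^4s^4$ choices, so $\rho^{rs}\le30r^4s^4/x(F)$. This bounds $x(F)$ in terms of $\rho$. ∎

*Proof of Theorem 3.* We may assume $\mathrm{cr}(x)\ge k$. Apply Lemma 4 with $M:=\sqrt{\mathrm{cr}(x)/k}$. Then $\Delta$ has at most $6k$ faces, so some face contains crossings of total weight at least $M^2/6$. Let $F$ be the set of links with a piece in this face. Since $x(F)\le92M$, Lemma 5 applies with $\rho:=1/(6\cdot92^2)$. Hence $M^2/6\le x(F)^2\le W(\rho)^2$, and $\mathrm{cr}(x)=M^2k=O(k)$. ∎

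**Application to predicting the links of a tour.** We can now compute a single packing that gives substantial weight to most links of every admissible set.

**Corollary 6.** *In polynomial time we can compute a rational packing $p\in K(X)$ such that, for every admissible $O\subseteq E(X)$, we have $p_e>0$ for all $e\in O$ and*
$$\sum_{e\in O}\log^2(1/p_e)=O(k).$$

*Proof.* We first adapt the sampling proof of the crossing lemma. Let $x$ be a packing whose entries are at most $\tau$, where $0<\tau\le1$. Keep each site with probability $q:=\tau^{2/3}$. Keep each link $e$ between kept sites with probability $x_e/\tau$, all choices being independent.

A drawing of a simple graph with $k'$ vertices and $\chi$ crossings has at most $3k'+\chi$ edges. Crossing links have four distinct endpoints, so taking expectations gives
$$q^2\|x\|/\tau\le3qk+q^4\,\mathrm{cr}(x)/\tau^2.$$
By Theorem 3, there is thus a constant $\kappa$ such that
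$$\|x\|\le\tau^{1/3}\bigl(3k+\mathrm{cr}(x)\bigr)\le\kappa\,\tau^{1/3}k. \tag{3}$$

For $j=0,1,\dots$, use linear programming to find a packing $x^j$ that maximizes $\|x^j\|$ subject to all entries being at most $8^{-j}$. By (3) we have $\|x^j\|\le\kappa k2^{-j}$. Stop at the first index $J$ with $\|x^J\|<1$, so that $J=O(\log k)$. Define
$$\lambda_j:=8^{-j}/2,\qquad E_j:=\{e:x^j_e\ge\lambda_j\},\qquad p:=\sum_{j=0}^J2^{-j-1}x^j.$$
The vector $p$ is a packing, because $K(X)$ is convex and contains 0.

Let $O$ be admissible, and let $y$ be the indicator vector of $O\setminus E_j$. Then $(1-\lambda_j)x^j+\lambda_jy$ is a packing whose entries are at most $8^{-j}$. The optimality of $x^j$ implies
$$|O\setminus E_j|=\|y\|\le\|x^j\|\le\kappa k2^{-j}.$$
Since $\|x^J\|<1$, we have $O\subseteq E_J$. Also $|O|\le k$ by (1). So for each $j$, there are $O(k2^{-j})$ links of $O$ that first appear in $E_j$, and each of them has $p_e\ge2^{-4j-2}$. The sum in the statement is therefore at most $\sum_jO(k2^{-j})(4j+2)^2=O(k)$. ∎

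## 4 A short list of separators

A partition $(A,C,B)$ of $X$ *separates* a set of links if none of these links joins $A$ to $B$.

**Theorem 7.** *In $2^{O(\sqrt k)}n^{O(1)}$ time we can compute a list of $2^{O(\sqrt k)}$ partitions $(A,C,B)$ of $X$, each with $|A|,|B|\le11k/12$ and $1\le|C|=O(\sqrt k)$, such that every admissible subset of $E(X)$ is separated by one of them.*

We first prove a separator lemma for graphs with vertex costs. We then apply it with the cost of a vertex being, roughly, the number of bits needed to describe a step through it.

**Cheap closed walks.** Vertex separators whose cost is bounded by the Euclidean norm of the cost vector are known [7]. We need the separator to be a closed walk, so we include a proof, which follows Lipton and Tarjan [12] and Miller [14].

The cost of a walk is the sum of the costs of its vertices, with multiplicity. For a set $\Phi$ of faces, $\partial\Phi$ is the set of edges that have a face of $\Phi$ on exactly one side.

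**Lemma 8.** *Let $T$ be a connected plane multigraph whose faces have at most three sides. Let its vertices have costs $c(v)\ge1$, put $\Lambda:=(\sum_vc(v)^2)^{1/2}$, and let $X$ be a set of $k\ge4$ vertices. Then there are a set $\Phi$ of faces and a closed walk of cost $O(\Lambda)$ such that*

1. *$\partial\Phi$ is the set of edges that the walk traverses an odd number of times;*
2. *at least $k/12$ vertices of $X$ are incident to a face in $\Phi$, and at least $k/12$ are incident to a face outside $\Phi$.*

*Proof.* Assign each vertex of $X$ to an incident face. The weight of a face is the number of vertices assigned to it, which is at most three. Call a set of faces *balanced* if its weight lies in $[k/12,11k/12]$. Every balanced set has the second property.

*Levels.* Fix a root $s$. Let $\delta(v)$ be the minimum cost of a path from $s$ to $v$, not counting $v$ itself, and fix a corresponding shortest-path tree. Define
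$$L(t):=\{v:\delta(v)\le t<\delta(v)+c(v)\}.$$
The integral over $t$ of the cost of $L(t)$ is $\Lambda^2$. So for each $i\ge1$ there is a $t_i\in[i\Lambda,(i+1)\Lambda)$ such that $L(t_i)$ has cost at most $\Lambda$. Put $t_0:=0$. Note that $c(v)\le\Lambda$ for all $v$, and that distinct vertices of a face are adjacent.

*A fundamental cycle.* The non-tree edges form a spanning tree of the dual graph, of maximum degree three. The heaviest branch at a weighted centroid of that tree has weight between $(k-3)/3$ and $k/2$. Hence some non-tree edge $u_1u_2$ has a fundamental cycle that splits the faces into two sets $\Phi_1,\Phi_2$, each of weight at most $2k/3+1\le11k/12$.

Assume $\delta(u_1)\le\delta(u_2)$, and let $P_1,P_2$ be the tree paths from $s$ to $u_1,u_2$. Fix a face $f_0$ incident to $s$ and a face $f^*$ incident to the edge $u_1u_2$.

*Nested cycles.* Let $h(f)$ be the maximum of $\delta$ over the vertices of a face $f$. Let $\ell$ be the number of indices $i\ge1$ with $t_i<\delta(u_1)$. For $1\le i\le\ell$ we have $h(f_0)\le t_i<h(f^*)$. In the dual graph, define the following sets:

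- $D'_i$ is the component of $f^*$ among the faces with $h>t_i$;
- $U_i$ is the component of $f_0$ after removing $D'_i$;
- $D_i$ is the complement of $U_i$.

Both $U_i$ and $D_i$ are connected in the dual, so $\Gamma_i:=\partial D_i$ is a simple cycle. Each of its edges lies between a face with $h>t_i$ and a face with $h\le t_i$. Its vertices therefore lie in $L(t_i)$, and its cost is at most $\Lambda$. If some $D_i$ is balanced, we are done.

Otherwise, let $D_0$ be the set of all faces and put $D_{\ell+1}:=\emptyset$. Since $D_0\supseteq D_1\supseteq\dots\supseteq D_{\ell+1}$, some set $R:=D_i\setminus D_{i+1}$ has weight more than $5k/6$. Let $\Phi$ be the heavier of $R\cap\Phi_1$ and $R\cap\Phi_2$. Then $\Phi$ is balanced.

*The walk.* We claim that a vertex $v$ of $P_1\cup P_2$ that is incident to a face of $R$ satisfies
$$t_i-\Lambda<\delta(v)\le t_{i+1}+\Lambda. \tag{4}$$
If the lower bound fails, then $i\ge1$ and all faces around the tree path from $s$ to $v$ have $h\le t_i$. They then lie in $U_i$, a contradiction. If $i<\ell$ and $\delta(v)>t_{i+1}$, then all faces around the tree path from $v$ down to $u_1$ or $u_2$ lie in $D'_{i+1}$, again a contradiction. If $i=\ell$, then $\delta(v)\le\delta(u_1)+\Lambda\le t_{\ell+1}+\Lambda$. This proves (4).

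Let $P'_1,P'_2$ be the subpaths of $P_1,P_2$ formed by the vertices satisfying (4). Each has cost at most $5\Lambda$. Let $H$ be the union of these subpaths, of those of $\Gamma_i,\Gamma_{i+1}$ that are defined, and of the edge $u_1u_2$ if both its ends satisfy (4). Then $\partial\Phi\subseteq H$.

Each of these cycles separates $f_0$ from $f^*$. It therefore meets both $P_1$ and $P_2$, and it does so in vertices satisfying (4). If $i=0$, then both subpaths contain $s$. Hence $H$ is connected. Moreover, $H$ has bounded degree and total cost $O(\Lambda)$. Every vertex has even degree in $\partial\Phi$, so doubling the other edges of $H$ gives an Eulerian multigraph. An Euler tour of this multigraph is the required walk. ∎

**Routes.** Let $p$ be the packing from Corollary 6, and let $\Delta$ be given by Lemma 4 for $x=p$ and $M=1$. By Theorem 3, $\Delta$ has $O(k)$ vertices and faces.

A *station* is a vertex of $\Delta$ or a link $e$ with $p_e>0$. For a vertex $v$ we put $p_v:=1$. The *ports* of a vertex are its corners in $\Delta$, and the ports of a link are its pieces. Thus each port belongs to one face of $\Delta$.

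Give each port of a station $\sigma$ weight $p_\sigma$, and let $\nu(\sigma)$ be the number of its ports. The ports in one face have total weight at most $92+4=96$, so
$$\sum_\sigma p_\sigma\,\nu(\sigma)=O(k). \tag{5}$$
We define the cost of a station by
$$c(\sigma):=1+\left\lceil\log\frac{\nu(\sigma)}{p_\sigma}\right\rceil.$$

A *route* is a sequence of ports $(\alpha_1,\beta_1,\dots,\alpha_t,\beta_t)$ with the following two properties. The ports $\alpha_i$ and $\beta_i$, which may be equal, belong to the same station $\sigma_i$. For $i<t$, the ports $\beta_i$ and $\alpha_{i+1}$ belong to the same face. The route is *closed* if $\beta_t$ and $\alpha_1$ also belong to the same face. Its cost is $\sum_ic(\sigma_i)$.

**Lemma 9.** *For $L\ge1$ there are $k\cdot2^{O(L)}$ routes of cost at most $L$. They can be listed in $2^{O(L)}n^{O(1)}$ time.*

*Proof.* Give a route the value $\prod_ip_{\sigma_i}/\nu(\sigma_i)$, and sum the values of all routes with $t$ stations. Summing over $\beta_i$ cancels the factor $1/\nu(\sigma_i)$. Summing $p_{\sigma_i}$ over the choices for $\alpha_i$ gives at most 96 if $i>1$, and $O(k)$ if $i=1$. So the total is $O(k\cdot96^t)$.

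A route of cost at most $L$ has $t\le L$ and value at least $2^{-L}$, which gives the bound. Deleting the last station of a route lowers its cost, so depth-first search lists all these routes with polynomial overhead. ∎

A closed route defines a closed curve. The curve goes from $\alpha_i$ to $\beta_i$ by passing through the vertex $\sigma_i$, or by following the curve of the link $\sigma_i$. It then goes from $\beta_i$ to the next port through their common face.

Let $C$ consist of the sites that are stations of the route, together with the endpoints of the links that are stations of the route. The curve avoids $X\setminus C$. Split $X\setminus C$ into two classes $A$ and $B$, where two sites are in the same class if a generic arc between them crosses the curve an even number of times.

The faces of $\Delta$ are open disks without sites of $X$. Hence any two curves defined by the same route are homotopic in the sphere minus $X\setminus C$. The partition $(A,C,B)$ therefore depends only on the route, up to exchanging $A$ and $B$. It can be computed in polynomial time.

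**Some cheap route fits the tour.** The routes were defined without knowing the tour. We now show that they suffice for every admissible set.

**Lemma 10.** *For every admissible $O\subseteq E(X)$, there is a closed route of cost $O(\sqrt k)$ whose partition $(A,C,B)$ separates $O$ and satisfies $|A|,|B|\le11k/12$.*

*Proof.* By Corollary 6, every link of $O$ is a station. Overlay $\Delta$ with the curves of $O$. On each of these curves, insert two vertices, one very close to each end. We call the part between them the *core* of the link. The cores contain all crossings with $\Delta$, and they are pairwise disjoint because $O$ is admissible.

The overlay is a connected plane multigraph. Add diagonals until every face has at most three sides, and then contract each core to a vertex. This gives a connected plane multigraph $T$ with vertex set $V(\Delta)\cup O$, whose faces have at most three sides.

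We bound the costs of its $O(k)$ vertices. Every station satisfies
$$c(\sigma)\le2+\log\bigl(1+p_\sigma\nu(\sigma)\bigr)+2\log(1/p_\sigma).$$
Since $\log^2(1+t)=O(t)$ for $t\ge0$, Equation (5) and Corollary 6 give
$$\sum_{\sigma\in V(T)}c(\sigma)^2=O\Bigl(k+\sum_\sigma p_\sigma\nu(\sigma)+\sum_{e\in O}\log^2(1/p_e)\Bigr)=O(k).$$
Lemma 8 now provides a set $\Phi$ of faces of $T$ and a closed walk of cost $O(\sqrt k)$.

Undo the contraction, and let the walk follow the core whenever it passes through a link. Each edge of $T$ runs inside a face of $\Delta$ or along its boundary. In the second case, push it slightly into an adjacent face, sliding any end that lies on a curve along that curve. Every edge of the walk now joins two ports within one face of $\Delta$. Thus the walk has become a curve defined by a closed route with the same stations and the same cost. Let $(A,C,B)$ be the partition of this route.

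A site of $X\setminus C$ is not on the walk, so the faces of $T$ around it are either all in $\Phi$ or all outside $\Phi$. By the first property in Lemma 8, these two cases are exactly the classes $A$ and $B$. The second property then gives $|A|,|B|\le11k/12$.

Finally, let $e=ab\in O$ with $a,b\notin C$. Then $e$ is not a station of the route, so the path $a,e,b$ in $T$ is disjoint from the walk. Hence $a$ and $b$ are in the same class. ∎

*Proof of Theorem 7.* List the closed routes of cost at most $L$, where $L=O(\sqrt k)$ is the bound from Lemma 10. Keep the partitions with $|A|,|B|\le11k/12$. Each has $|C|\le2L$. If $C$ is empty, move an arbitrary site into it. The theorem follows from Lemmas 9 and 10. ∎

## 5 TSP in planar graphs and polygonal domains

A *subproblem* is a pair $(X,Z)$ with $\emptyset\ne Z\subseteq X\subseteq S$. A *partial tour* for it is a multiset $F$ of links from $E(X)$ such that the sites of $X\setminus Z$ have degree two, the sites of $Z$ have degree at most two, and every component of $(X,F)$ meets $Z$.

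A multiset $F'$ of links without endpoints in $X\setminus Z$ *completes* $F$ if the multiset sum $F+F'$ is a tour. Since $Z\ne\emptyset$, any multiset of links from $E(X)$ that can be completed is a partial tour.

We use the following theorem of Bodlaender, Cygan, Kratsch, and Nederlof [4]. Given a family $\mathcal A$ of weighted partitions of a set $Z$, one can compute in $|\mathcal A|^{O(1)}2^{O(|Z|)}$ time a subfamily of size at most $2^{|Z|}$ with this property: for every partition $q$ of $Z$, the minimum weight of a member whose join with $q$ is $\{Z\}$ is the same in the subfamily as in $\mathcal A$. Only the order of the weights matters here.

To *reduce* a family of partial tours, we group them by their degrees on $Z$. In each group we apply the theorem to the partitions of $Z$ into connected components, with lengths as weights. At most $6^{|Z|}$ partial tours remain.

Suppose $F'$ completes $F$, and let $q$ be the partition of $Z$ induced by the components of $F'$. Then $F'$ completes another partial tour of the same group exactly when the join of its partition with $q$ is $\{Z\}$. Hence, for every $F'$, reduction preserves the minimum length of a partial tour that $F'$ completes.

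**The algorithm.** We compute a table of partial tours for $(X,Z)$ recursively. If $|X|$ is below a sufficiently large constant, the table contains all partial tours. Otherwise, for each partition $(A,C,B)$ from Theorem 7, we compute the tables of
$$(X_1,Z_1):=\bigl(A\cup C,\ (Z\cap A)\cup C\bigr)\quad\text{and}\quad(X_2,Z_2):=\bigl(B\cup C,\ (Z\cap B)\cup C\bigr).$$
We form all sums of one entry from each of the two tables, and keep those that are partial tours for $(X,Z)$. We collect these over all partitions and reduce the resulting family. The initial call is $(S,\{a\})$ for an arbitrary site $a$, and we return a shortest tour in its table.

**Theorem 11.** *Subset TSP with $m$ sites in an undirected planar graph with $n$ vertices and non-negative edge lengths can be solved deterministically in $2^{O(\sqrt m)}+n^{O(1)}$ time.*

*Proof.* We prove the following by induction. If $F$ is an admissible partial tour for $(X,Z)$ and $F'$ completes $F$, then $F'$ completes a table entry that is no longer than $F$. Note that $F'$ need not be admissible.

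The base case is clear. Otherwise, some listed partition $(A,C,B)$ separates $F$. Let $F_1:=F\cap E(X_1)$ and $F_2:=F\setminus F_1\subseteq E(X_2)$. Both sets are admissible.

In the first subproblem, $F_2+F'$ completes $F_1$. By induction it completes an entry $\hat F_1$ that is no longer than $F_1$. In the second subproblem, $\hat F_1+F'$ now completes $F_2$, and hence an entry $\hat F_2$ that is no longer than $F_2$. Thus $F'$ completes $\hat F_1+\hat F_2$. This sum is considered by the algorithm, and the reduction retains an entry that is at least as good for $F'$. This finishes the induction.

Taking $F$ to be an admissible optimal tour and $F'=\emptyset$ shows that the algorithm is correct.

For the running time, choose the base-case constant so that $|X_1|,|X_2|\le\frac{23}{24}|X|$. A subproblem at depth $i$ then has at most $m_i:=(23/24)^im$ sites, and $\sum_i\sqrt{m_i}=O(\sqrt m)$. So the number of recursive calls is $2^{O(\sum_i\sqrt{m_i})}=2^{O(\sqrt m)}$, and $|Z|=O(\sqrt m)$ in every call. Each call therefore takes $2^{O(\sqrt m)}n^{O(1)}$ time, excluding recursion. The total is $2^{O(\sqrt m)}n^{O(1)}$, and the inequality $yz\le y^2+z^2$ gives the stated form. ∎

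**Applications.** We return to geodesic distances, in the real RAM model with square roots.

**Corollary 12.** *Let $P$ be a connected polygonal domain, possibly with holes, or a polyhedral terrain, with $n$ vertices. A shortest closed curve in $P$ through $m$ given sites can be computed in $2^{O(\sqrt m)}+n^{O(1)}$ time.*

*Proof.* Compute a shortest path in $P$ for each pair of sites. This takes polynomial time, using the visibility graph for a polygonal domain and the algorithm of [15] for a terrain. The overlay of these polygonal paths is a planar graph with $(n+m)^{O(1)}$ vertices. Give each edge its Euclidean length. The graph lies in $P$ and contains a shortest path between any two sites, so its distances between sites are the geodesic distances. Now apply Theorem 11. ∎
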